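# Pham–Brieskorn hypersurfaces are rigid, and smooth hypersurfaces of degree at least three contain no polar cylinder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a weighted homogeneous hypersurface of dimension at least two with an isolated singularity admits a nontrivial $\mathbb G_a$-action if and only if its Hessian at the singular point has rank at least two. This proves the Pham–Brieskorn rigidity conjecture in all dimensions. We also prove that a smooth complete intersection of dimension at least three, with a defining equation of degree at least three, contains no cylinder. In particular, there are smooth rational Fano varieties without cylinders. The proof is a parity argument on the space of formal loops.

## 1. Introduction

We work over an algebraically closed field $\Bbbk$ of characteristic zero. An affine variety, or its coordinate ring, is *rigid* if it has no nonzero locally nilpotent derivation (LND), equivalently no nontrivial $\mathbb G_a$-action. A polynomial is *rigid* if no nonzero LND of the polynomial ring kills it. A *cylinder* is a nonempty open subset isomorphic to $T\times\mathbb A^1$ with $T$ affine.

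### Previous results

Kikteva [K2] recently showed that the rigid polynomial $x^2+y^3+z^3$ is not substitution-rigid, answering a question of Freudenburg [Fr, Question 11.9]. Its general level sets are dominated by families of polynomial curves, although no $\mathbb G_a$-action preserves it. This illustrates the main difficulty in proving rigidity: one must exclude group actions on varieties that carry many polynomial curves. Two well-known problems are of this kind.

**The Pham–Brieskorn conjecture** ([KZ], [FZ]; see [CPPZ, Conjecture 1.22]) asserts that, for $N\ge3$, the hypersurface
$$x_1^{a_1}+\dots+x_N^{a_N}=0$$
is rigid if all $a_i\ge2$ and at most one $a_i$ equals $2$. It was known in the following cases:

- $N=3$ (Kaliman–Zaidenberg [KZ]);
- $\sum 1/a_i\le1$ (Flenner–Zaidenberg [FZ]);
- exponents $(3,3,3,3)$ (Cheltsov–Park–Won [CPW]);
- exponents satisfying various divisibility conditions (see Chitayat–Daigle [CDa]);
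- $N=4$ (Chitayat–Dubouloz [CDu]).

The general case is listed as a conjecture in the September 2026 survey [Ch, Conjecture 10.2].

**The cylinder problem** asks whether every smooth rational variety, or every smooth rational Fano variety, contains a cylinder ([CDP]; [CPPZ, Questions 1.3 and 1.4]). Rational cubic fourfolds are singled out in [CPPZ] as an unknown case. The standard obstructions, which come from irrationality or from the $\alpha$-invariant, do not apply to them.

### New results

Give $x_1,\dots,x_N$ positive integer weights $w_1,\dots,w_N$. Let $F=(F_1,\dots,F_h)$ be weighted homogeneous polynomials of positive degrees $d_1,\dots,d_h$. Put $d=d_1$, $n=N-h$ and $X=\{F=0\}\subset\mathbb A^N$.

**Theorem A.** *Suppose that $n\ge2$ and:*

- **(S)** *the Jacobian matrix $F'$ has rank $h$ at every point of $X\setminus\{0\}$;*
- **(W)** *$2w_i<d$ for all $i\ge2$, and either $2w_1<d$ or the monomial $x_1^2$ occurs in $F_1$.*

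*Then $X$ is rigid.*

For hypersurfaces this gives a complete classification.

**Theorem B.** *Let $N\ge3$, and let $F\in\Bbbk[x_1,\dots,x_N]$ be weighted homogeneous of degree $d$ with an isolated singular point at the origin. The following are equivalent:*

1. *the ring $\Bbbk[x]/(F)$ is rigid;*
2. *the polynomial $F$ is rigid;*
3. *the Hessian of $F$ at the origin has rank at most one;*
4. *$d\ne w_i+w_j$ for all $i\ne j$.*

*In particular, the Pham–Brieskorn conjecture holds in every dimension.*

**Theorem C.** *Let $Y\subset\mathbb P^{N-1}$ be a smooth complete intersection of dimension at least three, one of whose defining degrees is at least three. Then $Y$ contains no cylinder.*

The Fermat cubic of any even dimension $2k\ge4$ contains two disjoint $k$-planes and is therefore rational. So both forms of the cylinder problem have a negative answer.

Section 7 gives three more consequences. We prove a conjecture of Dubouloz–Kim–Kishimoto–Won on weighted hypersurfaces. We show that polynomial automorphisms preserving a nonsingular form of degree at least three in $N\ge3$ variables are linear. Finally, every nonsingular form of degree $3\le d<N$ is a counterexample to Freudenburg's question.

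### The method

We consider certain subvarieties $Z$ of the loop space $\Bbbk((s))^N$ whose general tangent spaces are $\Bbbk[[s]]$-modules. To each we attach an integer $\kappa(Z)$. Informally, it counts the polynomial curves through a general point of $X$ whose expansion at infinity lies in $Z$.

A $\mathbb G_a$-action produces a $Z$ with $\kappa(Z)=1$, because exactly one orbit passes through each point. On the other hand, $\kappa(Z)$ is always even. To prove this we deform the equation $F_1=0$ to $F_1=\varepsilon s^{-K}$, where $K$ is a suitable power of $2$, and study the fixed points of the rotations $s\mapsto\zeta s$.

Several ingredients have classical sources. Section 2 is a $K$-theoretic form of equivariant multiplicity (compare [Br]). The use of loop rotation to count rational curves goes back to Givental [Gi]. The varieties $Z$ are modelled on the contact loci of [ELM], and Lemmas 2 and 3 rest on the generic validity of Whitney's condition (a) and Thom's condition $a_f$. We prove everything that we need from these theories.

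In Sections 2–6 we assume the hypotheses of Theorem A. The scheme $\{F=0\}$ is then a connected normal complete intersection, hence an integral variety of dimension $n$.

## 2. Equivariant multiplicities

Let $W$ be a finite-dimensional representation of $\mathbb G_m$ whose fixed subspace is $W_0=\mathbb A^N\supset X$. Thus
$$\Bbbk[W]=\Bbbk[W_0][u_1,\dots,u_r],$$
where $\Bbbk[W_0]$ has degree $0$ and $u_k$ has degree $j_k\in\mathbb Z\setminus\{0\}$. This grading is unrelated to the weights $w_i$. Write $W^{(m)}$ for the subspace fixed by the $m$-th roots of unity.

Let $\eta$ be the generic point of $X$. For a closed set $S\subset W$, let $\dim_XS$ be the largest dimension of a component of $S$ containing $X$, or $-\infty$ if there is none.

Let $M$ be a finitely generated graded $\Bbbk[W]$-module with $\operatorname{Supp}M\cap W_0\subset X$. The Koszul homology modules $H_p(u;M)$ are finitely generated graded $\Bbbk[W_0]$-modules supported in $X$. So we may define
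$$\chi_M(q)=\frac{\sum_{p,j}(-1)^p\operatorname{length}_\eta\big(H_p(u;M)_j\big)\,q^j}{\prod_k(1-q^{j_k})}.$$
For an invariant subvariety $Y$, put $\chi_Y=\chi_{\Bbbk[Y]}$. The Koszul complex gives the following properties.

**(a)** $\chi$ is additive in short exact sequences. Shifting the grading multiplies it by a power of $q$. If $X\not\subset\operatorname{Supp}M$, then $\chi_M=0$.

**(b)** $\chi_X=1$.

**(c)** Adjoin a new variable $u$ of degree $j\neq0$. Then $\chi_M$ is unchanged if $u$ acts on $M$ by zero, and $\chi_{M[u]}=\chi_M/(1-q^j)$.

**(d)** Suppose that $Y\supset X$ is smooth at $\eta$, and that the conormal space of $X$ in $Y$ at $\eta$ has a homogeneous basis of nonzero degrees $i_1,\dots,i_k$. Then $\chi_Y=\prod_l(1-q^{i_l})^{-1}$.

To see (d), lift the basis to homogeneous functions. They form a regular sequence generating the maximal ideal of $\mathcal O_{Y,\eta}$, so (a) and (b) apply.

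**Lemma 1.** *At a primitive $m$-th root of unity $\zeta$, the function $\chi_M$ has a pole of order at most $\dim_X(\operatorname{Supp}M\cap W^{(m)})-n$.*

*Proof.* We use induction on $\dim\operatorname{Supp}M$. The module $M$ has a finite filtration whose quotients are shifts of modules $\Bbbk[Y]$, with $Y\subset\operatorname{Supp}M$ irreducible and invariant. By (a) we may assume that $M=\Bbbk[Y]$ and $X\subset Y$. If $Y\subset W_0$, then $Y=X$ and (b) applies.

Otherwise choose $u_k$ not vanishing identically on $Y$, with $m\nmid j_k$ if possible. Then
$$(1-q^{j_k})\chi_M=\chi_{M/u_kM}.$$
If $m\nmid j_k$, the factor $1-q^{j_k}$ does not vanish at $\zeta$, and we conclude by induction. If $m\mid j_k$, then $Y\subset W^{(m)}$ by our choice. The factor has a simple zero at $\zeta$, and $\operatorname{Supp}(M/u_kM)$ has dimension at most $\dim Y-1$. Again we conclude by induction. ∎

## 3. Lattice varieties

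Put $O=\Bbbk[[s]]$. A *window* is a finite-dimensional $O$-module
$$V=\bigoplus_{i=1}^N s^{-p_i}O/s^{b_i}O,\qquad p_i\ge0,\quad b_i\ge1,$$
regarded as an affine space. For $Z\subset V$, let $\widehat Z\subset\bigoplus_i s^{-p_i}O$ be its preimage.

The group $\mathbb G_m$ acts on $V$ by *rotation*, $\gamma(s)\mapsto\gamma(qs)$. We give the coordinates "coefficient of $s^j$" degree $j$. The fixed subspace is the space $\mathbb A^N$ of constant loops, and $V^{(m)}$ consists of the series in $s^m$.

**Definition.** An irreducible closed subvariety $Z\subset V$ is a *lattice variety* if $T_\gamma Z$ is an $O$-submodule of $V$ for general $\gamma\in Z$. Its *index* is
$$\operatorname{ind}Z=\dim Z-\sum_i b_i.$$

The first key fact is that the fixed loci of a lattice variety are small.

**Lemma 2.** *For every lattice variety $Z$ and every $m\ge1$,*
$$\dim(Z\cap V^{(m)})\le\sum_i\lceil b_i/m\rceil+\frac{\operatorname{ind}Z}{m}.$$

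*Proof.* Choose a resolution $\pi:\widetilde Z\to Z$ on which the Gauss map extends to a morphism $z\mapsto T(z)\in\operatorname{Gr}(\dim Z,V)$. Each $T(z)$ is an $O$-submodule and contains the image of $d\pi_z$, since these conditions are closed and hold generically.

Let $Y$ be a component of $Z\cap V^{(m)}$, and let $E$ be a component of $\pi^{-1}(Y)$ dominating $Y$, both with reduced structure. For general $z\in E$, generic smoothness gives $d\pi(T_zE)=T_{\pi(z)}Y$. Hence, with $T=T(z)$,
$$\dim Y\le\dim(T\cap V^{(m)}).$$

Define the index of an $O$-lattice in $\Bbbk((s))^N$ to be minus the $s$-order of the determinant of a basis. This is its dimension relative to $O^N$. The lattice $\Lambda=\widehat T$ has index $\operatorname{ind}Z$. The intersection $\Lambda_0=\Lambda\cap\Bbbk((s^m))^N$ is a $\Bbbk[[s^m]]$-lattice, and its index with respect to the parameter $s^m$ is
$$r_0=\dim(T\cap V^{(m)})-\sum_i\lceil b_i/m\rceil.$$
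The $O$-lattice $O\Lambda_0$ has index $mr_0$ and is contained in $\Lambda$. Thus $mr_0\le\operatorname{ind}Z$. ∎

The second key fact is that lattice varieties specialize to lattice varieties.

**Lemma 3.** *Let $\mathcal Z\subset V\times\mathbb A^1$ be an irreducible closed subvariety on which the last coordinate $\varepsilon$ is nonconstant. Suppose that $T\mathcal Z\cap\ker d\varepsilon$ is an $O$-submodule of $V$ at a general point. Then every irreducible component of every fibre of $\varepsilon:\mathcal Z\to\mathbb A^1$ is a lattice variety.*

*Proof.* Choose a resolution $\pi:\widetilde{\mathcal Z}\to\mathcal Z$ on which $T\mathcal Z\cap\ker d\varepsilon$ extends to a morphism $z\mapsto T(z)\in\operatorname{Gr}(\dim\mathcal Z-1,V)$. Every $T(z)$ is an $O$-submodule.

A component $Z'$ of the fibre $\varepsilon=\varepsilon_0$ has codimension one in $\mathcal Z$, so it is dominated by a prime divisor $E\subset\widetilde{\mathcal Z}$. Near a general point of $E$, write $\varepsilon-\varepsilon_0=vg^k$, where $v$ is a unit, $g$ is a local equation of $E$, and $k\ge1$. The regular form
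$$\omega=g^{1-k}d\varepsilon=kv\,dg+g\,dv$$
is nowhere zero near this point. Its kernel is $\ker d\varepsilon$ off $E$, and it is $TE$ along $E$.

The inclusion $d\pi(\ker\omega_z)\subset T(z)$ holds generically, hence also along $E$. So $T_{\pi(z)}Z'\subset T(z)$ for general $z\in E$. The dimensions agree, so equality holds. ∎

## 4. The count

Fix an integer $L\ge1$, to be chosen in Section 6, and put
$$c=(dL)!\,.$$
From now on all windows have $b_i\ge c$.

The *level* of $Z\subset V$ is the least $\ell\ge0$ such that $\operatorname{ord}_s\gamma_i\ge-w_i\ell$ for all $\gamma\in\widehat Z$ and all $i$. It lies in $\frac1\nu\mathbb Z$, where $\nu=\operatorname{lcm}(w_1,\dots,w_N)$.

**Definition.** A lattice variety $Z$ is *admissible* if:

- it is invariant under rotation;
- it has index $1-hc$ and level at most $L$;
- $F(\gamma)\in s^cO^h$ for all $\gamma\in\widehat Z$.

The constant loops in an admissible variety lie in $X$, so Section 2 applies to it. Put
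$$e_m=\sum_i\lceil b_i/m\rceil-h\lceil c/m\rceil,\qquad \rho(q)=\frac{\prod_{i=1}^N\prod_{j=1}^{b_i-1}(1-q^j)}{\prod_{j=1}^{c-1}(1-q^j)^h},\qquad \bar\chi_M=\rho\,\chi_M.$$
An admissible variety has dimension $e_1+1$.

The function $\rho$ vanishes to order $e_m-n$ at a primitive $m$-th root of unity $\zeta$. So Lemma 1 gives
$$\text{pole order of }\bar\chi_M\text{ at }\zeta\ \le\ \dim_X(\operatorname{Supp}M\cap W^{(m)})-e_m.\tag{1}$$
We use this for $W=V$ and for $W=V\times\mathbb A^1$.

Each $\bar\chi_M$ is an element of $\mathbb Z[q^{\pm1}]$ divided by a product of cyclotomic polynomials. By Gauss's lemma, a function of this form with no pole at any root of unity lies in $\mathbb Z[q^{\pm1}]$.

**Lemma 4.** *Let $Z$ be a lattice variety of index $1-hc$.*

1. *If $2\le m\le dL$, then $\dim(Z\cap V^{(m)})\le e_m$.*
2. *If $Z$ is admissible, then $\dim_X(Z\cap V^{(m)})\le e_m$ for all $m\ge2$. If moreover $Z$ has level $0$, this also holds for $m=1$.*

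*Proof.* In part 1 we have $m\mid c$. Lemma 2 bounds the dimension by $e_m+1/m$, and the dimension is an integer.

For part 2 it remains to treat two cases: $m>dL$, and level $0$. In both, points of $Z\cap V^{(m)}$ have no poles; in the first case this is because $w_iL\le dL<m$. Consider the set of all pole-free $\gamma\in V^{(m)}$ with $F(\gamma)\equiv0\bmod s^c$. Its open part $\gamma(0)\neq0$ is the product of an affine space and a jet space, in the variable $s^m$, of the smooth variety $X\setminus\{0\}$. This open part has dimension
$$n\lceil c/m\rceil+\sum_i\big(\lceil b_i/m\rceil-\lceil c/m\rceil\big)=e_m,$$
and it meets every component of $Z\cap V^{(m)}$ that contains $X$. ∎

For admissible $Z$, inequality (1) and Lemma 4 show that $(1-q^{-1})\bar\chi_Z\in\mathbb Z[q^{\pm1}]$. Define the *count*
$$\kappa(Z)=\big[(1-q^{-1})\bar\chi_Z(q)\big]_{q=1}\in\mathbb Z.$$
The same two results show that $\kappa(Z)=0$ when $Z$ has level $0$.

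**Change of window.** Increasing some $p_i$ embeds $Z$ in a larger window. Increasing some $b_i$ by one replaces $Z$ by its preimage $Z\times\mathbb A^1$. Neither operation changes $\widehat Z$, the lattice property, the index or the level. By (c), neither changes $\bar\chi_Z$. Any two windows have a common enlargement, so admissibility and $\kappa(Z)$ depend only on $\widehat Z$.

## 5. The count is even

**Proposition 5.** *For every admissible $Z$, the integer $\kappa(Z)$ is even.*

*Proof.* We may assume that $Z$ has level $\ell>0$. Present $Z$ in the window with
$$p_i=\lfloor w_i\ell\rfloor,\qquad b_i=b-p_i,$$
where $b\ge c+\ell\max_\alpha d_\alpha$ is a sufficiently large integer. Put $O'=\Bbbk[[s^{1/\nu}]]$. The substitution
$$y_i=s^{w_i\ell}\gamma_i$$
embeds $V$ as an $O$-submodule of $(O'/s^bO')^N$. We have $F_\alpha(y)=s^{d_\alpha\ell}F_\alpha(\gamma)$. In particular, $F(\gamma)\bmod s^cO^h$ is a polynomial function of $\gamma\in V$.

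Define the *leading term* $\lambda:V\to\mathbb A^N$ by $\lambda(\gamma)=y(0)$. Then $\lambda(Z)\subset X$ and $\lambda(Z)\ne\{0\}$. A subvariety of $V$ on which $\lambda$ vanishes has level less than $\ell$. We argue by lexicographic induction on the pair
$$\big(\ell,\ \dim\overline{\lambda(Z)}\big).$$

**Step 1: choice of a power of two.** Condition (W) has the following consequence.

$(*)$ Suppose that $2w_1=d$, that $\gamma_1$ has a pole of order $p>0$, and that no other $\gamma_i$ has a pole. Then $F_1(\gamma)$ has a pole of order $2p$.

Some $\gamma\in\widehat Z$ has a pole, while $F_1(\gamma)$ has none. By (W) and $(*)$, this $\gamma$ has a pole in a coordinate with $2w_i<d$. Hence $d\ell>2w_i\ell\ge2$.

Let $K$ be the power of $2$ with
$$d\ell/2\le K<d\ell.$$
Then $2\le K<dL$. We claim:
$$\text{if }\gamma\in V^{(K)},\text{ then }F_1(\gamma)\text{ does not have a pole of order exactly }K.\tag{2}$$
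Indeed, if $2w_i<d$, then $w_i\ell<K$, so $\gamma_i$ has no pole. If $2w_1=d$, then $\gamma_1$ has either no pole or a pole of order $K$. By $(*)$, $F_1(\gamma)$ has either no pole or a pole of order $2K$. This proves (2).

**Step 2: deformation of $Z$.** By (S), there is a set $I$ of $h$ indices such that the minor $\Delta=\det(\partial F_\alpha/\partial x_i)_{i\in I}$ does not vanish identically on $\lambda(Z)$. Put
$$V^\circ=\{\gamma\in V:\Delta(\lambda(\gamma))\ne0\},\qquad Z^\circ=Z\cap V^\circ.$$

Let $\varepsilon\in\Bbbk$, and let $y\in O'^N$ satisfy $\Delta(y(0))\ne0$. Since $d\ell-K>0$, Hensel's lemma gives a unique $y'\in O'^N$ with
$$y'(0)=y(0),\qquad y'_i=y_i\ \ (i\notin I),\qquad F(y')=F(y)+(\varepsilon s^{d\ell-K},0,\dots,0).$$
Solving order by order shows that $y'\bmod s^b$ is a regular function of $\varepsilon$ and $y\bmod s^b$. In the original coordinates, these conditions read
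$$\operatorname{ord}(\gamma'_i-\gamma_i)>-w_i\ell,\qquad\gamma'_i=\gamma_i\ \ (i\notin I),\qquad F(\gamma')=F(\gamma)+(\varepsilon s^{-K},0,\dots,0).$$
If $\gamma\in\Bbbk((s))^N$, uniqueness shows that $\gamma'$ is invariant under the Galois group of $\Bbbk((s^{1/\nu}))/\Bbbk((s))$. So $\gamma'\in\Bbbk((s))^N$.

We obtain an algebraic family of automorphisms $\Theta_\varepsilon:\gamma\mapsto\gamma'$ of $V^\circ$, with
$$\Theta_0=\mathrm{id},\qquad \Theta_\varepsilon^{-1}=\Theta_{-\varepsilon},\qquad \lambda\circ\Theta_\varepsilon=\lambda.$$
By uniqueness, the family is equivariant for rotation if $\varepsilon$ is given degree $-K$.

The differential of $\Theta_\varepsilon$ is $O$-linear. Indeed, in the coordinates $y$ it is the map $\xi\mapsto\xi'$ determined by the $O'$-linear equations $\xi'_i=\xi_i$ for $i\notin I$ and $F'(y')\xi'=F'(y)\xi$.

Let $\mathcal Z\subset W=V\times\mathbb A^1$ be the closure of
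$$\{(\Theta_\varepsilon(\gamma),\varepsilon):\gamma\in Z^\circ,\ \varepsilon\in\Bbbk\}.$$
It is irreducible and invariant, of dimension $e_1+2$. All its points satisfy
$$F(\gamma)\equiv(\varepsilon s^{-K},0,\dots,0)\bmod s^c,\qquad\lambda(\gamma)\in\overline{\lambda(Z)}.\tag{3}$$
In particular $\mathcal Z\cap W_0\subset X$, so $\bar\chi_{\mathcal Z}$ is defined. By Lemma 3, every component of every fibre of $\varepsilon$ is a lattice variety of index $1-hc$. The components of the fibre $\varepsilon=0$ are also invariant, so by (3) they are admissible.

The intersection $\mathcal Z\cap(V^\circ\times\mathbb A^1)$ is isomorphic over $\mathbb A^1$ to $Z^\circ\times\mathbb A^1$. Hence the cycle of the fibre $\varepsilon=0$ has the form
$$Z+\sum_jm_jZ_j,\qquad m_j\in\mathbb Z_{>0},\quad Z_j\subset V\setminus V^\circ.$$
By (3), $\lambda(Z_j)\subset\overline{\lambda(Z)}\cap\{\Delta=0\}$. So either $Z_j$ has level less than $\ell$, or it has level $\ell$ and $\dim\overline{\lambda(Z_j)}<\dim\overline{\lambda(Z)}$. By induction, every $\kappa(Z_j)$ is even.

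**Step 3: the poles of $\bar\chi_{\mathcal Z}$.** We apply (1) at a primitive $m$-th root of unity.

- If $m=1$, the pole has order at most $2$, since $\dim\mathcal Z=e_1+2$.
- If $m\mid K$ and $1<m<K$, apply Lemma 4(1) to the components of each fibre of $\varepsilon$. This gives $\dim(\mathcal Z\cap W^{(m)})\le e_m+1$, so the pole is at most simple.
- If $m\nmid K$, then $\varepsilon=0$ on $W^{(m)}$. By Lemma 4(2), applied to $Z$ and the $Z_j$, there is no pole.
- If $m=K$, then (2) and (3) force $\varepsilon=0$ on $\mathcal Z\cap W^{(K)}$. By Lemma 4(2) again, there is no pole.

Every proper divisor of $K$ divides $K/2$. Therefore
$$P(q):=(1-q^{-1})(1-q^{-K/2})\,\bar\chi_{\mathcal Z}(q)\in\mathbb Z[q^{\pm1}].$$
Let $M=\Bbbk[\mathcal Z]/(\varepsilon)$. Then $\bar\chi_M=(1-q^{-K})\bar\chi_{\mathcal Z}$, and so
$$(1-q^{-1})\bar\chi_M=(1+q^{-K/2})P(q).\tag{4}$$

Filter $M$ by shifts of coordinate rings of irreducible invariant varieties. The variety $Z$ occurs once, and $Z_j$ occurs $m_j$ times. Every other variety that occurs has dimension at most $e_1$, so by (1) its $\bar\chi$ is regular at $q=1$. Evaluating (4) at $q=1$ gives
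$$\kappa(Z)+\sum_jm_j\kappa(Z_j)=2P(1).$$
Hence $\kappa(Z)$ is even. ∎

## 6. An additive group action gives count one

**Proposition 6.** *If $X$ is not rigid, then for a suitable $L$ there is an admissible $Z$ with $\kappa(Z)=1$.*

*Proof.* Let $D\ne0$ be an LND of $\Bbbk[X]$. By the local slice theorem [Fr, Principle 11], there are polynomials $f_1,\dots,f_n$, algebraically independent on $X$, such that on $X$
$$Df_1=\dots=Df_{n-1}=0,\qquad Df_n\ne0,\qquad D^2f_n=0.$$
Let $v$ be a polynomial representing $Df_n$. The Jacobian determinant $g$ of $(F_1,\dots,F_h,f_1,\dots,f_n)$ does not vanish identically on $X$. Put $U=X\cap\{g\ne0\}$.

**Step 1: extending the action to first order.** Let $A=\Bbbk[x,1/g][\tau]$ and $\mathfrak a=(F_1,\dots,F_h)A$. Lift $\exp(\tau D)$ to a vector $\phi(x,\tau)$ of polynomials with $\phi(x,0)=x$. Regarding $F$ as a column, we have
$$F(\phi)=F+\tau HF$$
for some $h\times h$ matrix $H$ over $A$.

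The action preserves the smooth locus of $X$. So $F'(\phi)$ has rank $h$ everywhere on the affine variety $U\times\mathbb A^1$, and it has a right inverse modulo $\mathfrak a$. Choose an $N\times h$ matrix $G$ over $A$ with $F'(\phi)G\equiv-H\bmod\mathfrak a$, and put $\psi=\phi+\tau GF$. Then $\psi(x,0)=x$, and
$$F_\alpha(\psi)=F_\alpha+\sum_{\beta,\beta'}P_{\alpha\beta\beta'}F_\beta F_{\beta'},\qquad f_i(\psi)=f_i+\delta_{in}\tau v+\sum_\beta Q_{i\beta}F_\beta\tag{5}$$
for some $P_{\alpha\beta\beta'},Q_{i\beta}\in A$.

Choose $L\ge1$ at least as large as the $\tau$-degrees of $\psi$ and of all these coefficients. This fixes $c=(dL)!\ge L$.

**Step 2: the variety $Z$.** Take the window with all $p_i=L$ and all $b_i=b$. Here $b\ge c$ is so large that $F(\gamma)$ and the $f_i(\gamma)$ are well defined modulo $s^c$ for $\gamma\in V$. Let $Z'\subset V$ be the closed subscheme defined by
$$F(\gamma)\in s^cO^h,\qquad f_1(\gamma),\dots,f_{n-1}(\gamma)\in O,\qquad f_n(\gamma)\in s^{-1}O.$$
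It is invariant under rotation and contains $X$.

The Zariski tangent space of $Z'$ at $\gamma$ is obtained by imposing the same conditions on $F'(\gamma)\xi$ and $f_i'(\gamma)\xi$. It is therefore an $O$-submodule of $V$. At a constant loop $x\in U$, use the differentials of $F$ and $f$ at $x$ as linear coordinates. Then
$$T_xZ'=(s^cO/s^bO)^h\oplus(O/s^bO)^{n-1}\oplus(s^{-1}O/s^bO),\tag{6}$$
which has dimension $Nb-hc+1$.

Let $J$ be the variety of $\gamma\in\Bbbk[s]^N$ of degree less than $b$ with $\gamma(0)\in U$ and $F(\gamma)\equiv0\bmod s^c$. It is smooth of dimension $Nb-hc$. By (5) and the inequality $c\ge L$, the formula
$$(\gamma,t)\longmapsto\psi(\gamma,t/s)$$
defines a morphism $J\times\mathbb A^1\to Z'$. It sends $(x,0)$ to $x$, and its differential there is
$$(\xi,t)\longmapsto\xi+ts^{-1}D_x,$$
where $D_x$ is the value of the vector field $D$ at $x$. For general $x\in U$ we have $D_x\ne0$, so this differential is injective.

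It follows that $Z'$ has dimension at least $Nb-hc+1$ at such a point $x$. By (6), it is smooth of exactly this dimension at $x$.

Let $Z$ be the unique component of $Z'$ through $x$. It contains $X$, is invariant, and agrees with $Z'$ near its general point. Thus it is a lattice variety. It has index $1-hc$ and level at most $L$, so it is admissible.

**Step 3: the count.** By (6), the conormal space of $X$ in $Z$ has the following degrees:

- $-1$, with multiplicity one;
- each $j$ with $1\le j<c$, with multiplicity $N-h$;
- each $j$ with $c\le j<b$, with multiplicity $N$.

By (d), $\chi_Z=(1-q^{-1})^{-1}\rho^{-1}$. Hence $\kappa(Z)=1$. ∎

**Proof of Theorem A.** Proposition 5 holds for every $L$. If $X$ were not rigid, Proposition 6 would contradict it. ∎

## 7. Consequences

### Proof of Theorem B

Let $Q$ be the quadratic part of $F$.

*(3) implies (1) and (4).* The gradient of $F$ does not vanish identically on the $x_i$-axis. So $F$ contains a monomial $x_i^px_j$ with $p\ge1$, where possibly $j=i$. If $2w_i>d$, then $p=1$ and $j\ne i$. In that case $Q$ contains $x_ix_j$ but not $x_i^2$, so it has rank at least two. Hence (3) implies $2w_i\le d$ for all $i$.

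It follows that $Q$ involves only variables of weight $d/2$. On the coordinate subspace of those variables, $\nabla F=\nabla Q$ for degree reasons. So $Q$ is nondegenerate on that subspace. By (3) there is at most one such variable, and its square then occurs in $F$. After renumbering, this is (W). It implies (4), and Theorem A gives (1).

*(1) implies (2).* This is [K1, Remark 2]. Divide a nonzero LND killing $F$ by the largest possible power of $F$, and reduce modulo $F$.

*If (3) fails, then (2) and (4) fail.* Either $Q$ contains a monomial $x_ix_j$ with $w_i>w_j$, or it is a form of rank at least two in the variables of weight $d/2$. In the second case, after a linear change of those variables, it contains some $x_ix_j$ with $i\neq j$ but not $x_i^2$. In both cases $d=w_i+w_j$, so (4) fails.

Moreover $F=x_iG+C$, where $G$ and $C$ do not involve $x_i$. The polynomial $G$ has weighted degree $w_j$ and contains the monomial $x_j$. So we may take it as a new coordinate in place of $x_j$. For $k\ne i,j$, the nonzero triangular derivation
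$$x_j\partial_k-(\partial_kC)\partial_i$$
then kills $F=x_ix_j+C$. So (2) fails.

Finally, if all $a_i\ge2$, then $\sum x_i^{a_i}$ is weighted homogeneous with an isolated singularity. The rank of its Hessian at the origin is the number of exponents equal to $2$. This proves the Pham–Brieskorn conjecture. ∎

### Cylinders

We use the correspondence of Kishimoto–Prokhorov–Zaidenberg [KPZ] in the following form.

**Lemma 7.** *Let $B$ be a positively graded affine domain of dimension at least two, and let $Y=\operatorname{Proj}B$. Suppose that $\mathbb G_m$ acts freely on the part of the punctured cone lying over the smooth locus of $Y$. Then $B$ is non-rigid if and only if $D_+(f)$ is a cylinder for some homogeneous $f$ of positive degree.*

*Proof.* Suppose that $D_+(f)\cong T\times\mathbb A^1$. Replacing $T$ by a principal open subset, and $f$ by a multiple, we may assume that $T$ is smooth. Then $\operatorname{Spec}B_f$ is a $\mathbb G_m$-torsor over $T\times\mathbb A^1$. It is pulled back from $T$, because $\operatorname{Pic}(T\times\mathbb A^1)=\operatorname{Pic}T$. So $B_f=A[\tau]$ is a polynomial ring over a subring $A$, and the unit $f$ lies in $A$. For large $r$, the derivation $f^r\partial_\tau$ restricts to a nonzero LND of $B$.

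Conversely, a non-rigid $B$ has a nonzero homogeneous LND. Its kernel contains elements of positive degree, since $\dim B\ge2$. By the local slice theorem, inverting a suitable homogeneous element $f$ of the kernel gives $B_f=A_0[z^{\pm1}][\tau]$. Here $A_0$ has degree zero, $z$ and $\tau$ are homogeneous, and $\deg z>0$. The degree zero part of this ring is a polynomial ring in one variable over $A_0$. ∎

**Proof of Theorem C.** Number the equations so that $d_1\ge3$. The affine cone over $Y$ satisfies (S) and (W), so it is rigid.

By the Grothendieck–Lefschetz theorem, $\operatorname{Pic}Y$ is generated by $\mathcal O(1)$. Also $Y$ is projectively normal. The complement of a nonempty affine open subset of $Y$ is a divisor, so every such subset has the form $D_+(f)$. Now apply Lemma 7. ∎

A cylinder in a weighted projective hypersurface is *polar* if it has the form $D_+(f)$. For a well-formed quasi-smooth Fano hypersurface, these are exactly the anticanonical polar cylinders.

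**Corollary 8.** *Let $Y\subset\mathbb P(w_1,\dots,w_N)$, with $N\ge4$, be a well-formed quasi-smooth hypersurface of degree $d$ that is not a linear cone. Then $Y$ contains a polar cylinder if and only if $d=w_i+w_j$ for some $i\ne j$.*

For del Pezzo surfaces this is [DKKW, Conjecture 3.8].

*Proof.* By [Di, Proposition 8], $\operatorname{Sing}Y=Y\cap\operatorname{Sing}\mathbb P(w)$. The action of $\mathbb G_m$ is free over the smooth locus of a well-formed weighted projective space. So Lemma 7 and Theorem B apply. ∎

### Automorphisms

**Corollary 9.** *Let $F$ satisfy the equivalent conditions of Theorem B. Every automorphism of $\Bbbk[x]/(F)$ preserves the grading, and so does every automorphism of $\Bbbk[x]$ that fixes $F$. In particular, if $F$ is a nonsingular form of degree at least three, all these automorphisms are linear.*

*Proof.* We follow the method of [AG]. Let $\sigma$ be such an automorphism, let $E=\sum w_ix_i\partial_i$, and put $E'=\sigma E\sigma^{-1}$. The derivation $E'$ is locally finite. So its highest homogeneous component is locally nilpotent if it has positive degree, and its lowest is locally nilpotent if it has negative degree. In the case of $\Bbbk[x]$ we have $E'F=d\cdot F$, so the components of nonzero degree kill $F$. In both cases, Theorem B shows that $E'$ has degree zero.

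In the case of the quotient ring, lift $E'$ to a degree zero derivation of $\Bbbk[x]$. In both cases $E'-\alpha E$ then kills $F$ for some $\alpha\in\Bbbk$. The partial derivatives of $F$ form a regular sequence. Hence the derivations killing $F$ are generated by
$$(\partial_iF)\partial_j-(\partial_jF)\partial_i,\qquad i\neq j.$$
These have degree $d-w_i-w_j$, which is positive by (W). So $E'=\alpha E$. Since $E'$ and $E$ have the same eigenvalues, $\alpha=1$. Thus $\sigma$ commutes with $E$. ∎

### Substitution rigidity

A polynomial $F$ is *substitution-rigid* [K2] if the following holds. Whenever $g_1,\dots,g_N$ are algebraically independent elements of an affine domain, every LND of that domain that kills $F(g_1,\dots,g_N)$ kills each $g_i$.

**Corollary 10.** *Every nonsingular form $F$ of degree $d$ in $N$ variables, with $3\le d<N$, is rigid but not substitution-rigid.*

*Proof.* Rigidity follows from Theorem B. Consider
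$$\Gamma=\{(x,v)\in\mathbb A^N\times\mathbb A^N: F(x+tv)=F(x)\text{ for all }t\}.$$
For fixed $x$, this is a system of $d<N$ homogeneous equations in $v$, so it has a nonzero solution. Hence some irreducible component $\Gamma_0\not\subset\{v=0\}$ dominates the first factor.

The $\mathbb G_a$-action $(x,v)\mapsto(x+tv,v)$ preserves $\Gamma_0$ and the function $F(x)$. The functions $x_i$ are algebraically independent on $\Gamma_0$, and they are not all invariant. ∎
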